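\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Hn}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Mappings between Heisenberg groups]{On the extension problem for mappings between Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the pair $(\Hn,\Hn)$ has the H\"older extension property for every exponent less than one, and that it has the Lipschitz extension property when $n$ is even. The latter property is known to fail when $n$ is odd.
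\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg group $\Hn$ is the space $\R^{2n+1}$ with its standard contact structure and with the Carnot--Carath\'eodory metric $d$. A smooth map into $\Hn$ is usually no better than $\frac12$-H\"older continuous, and any larger exponent imposes a nonlinear differential constraint. Gromov \cite[0.5]{gromov2} posed the problem of describing the $\gamma$-H\"older maps between two Carnot--Carath\'eodory spaces, and of deciding when they are dense among continuous maps. A quantitative form of this question is the extension problem. Denote the H\"older constant of a map $f$ by $[f]_\gamma$. A pair of metric spaces $(X,Y)$ has the \emph{$\gamma$-H\"older extension property} if there is a constant $C$ such that every $\gamma$-H\"older map $f$ from a subset of $X$ to $Y$ has an extension $F:X\to Y$ with $[F]_\gamma\leq C[f]_\gamma$. For $\gamma=1$ this is the \emph{Lipschitz extension property}.

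The pair $(\R^m,\Hn)$ has the Lipschitz extension property if and only if $m\leq n$, see \cite{gromov2,BF,WY1}. For $m>n$ the obstruction persists below the exponent one. Indeed, strengthening Gromov's non-embedding theorem, Haj\l asz and Schikorra \cite{HS} showed that no embedding of the $n$-sphere in $\Hn$ has a $\gamma$-H\"older extension to the ball if $\gamma>\frac{n+1}{n+2}$; see also \cite{HMS}. Since $\mathbb H^m$ contains an isometric copy of $\R^m$, the same obstruction applies to $(\mathbb H^m,\Hn)$ for $m>n$. In the borderline case $m=n$ it disappears, but Balogh, Lang and Pansu \cite{BLP} found another one.

\begin{theorem}
\label{T1}
If $n$ is odd, then $(\Hn,\Hn)$ does not have the Lipschitz extension property.
\end{theorem}

The reason is that a map which multiplies the contact form by $\lambda$ has Jacobian $\lambda^{n+1}$, and this is nonnegative for odd $n$. The argument says nothing about even $n$, or about H\"older maps, and to our knowledge both cases have remained open. The positive results that we know of are obtained by forgetting the contact structure of the domain. For example, Wenger and Young \cite{WY3} proved that continuous maps from compact Riemannian $3$-manifolds to $\mathbb H^1$ can be approximated by $\gamma$-H\"older maps if $\gamma<\frac23$, and that this fails for $\gamma>\frac23$.

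Our main result settles both cases. The sign of the Jacobian turns out to be the only obstruction, and it is invisible to every H\"older exponent less than one.

\begin{theorem}
\label{T2}
Suppose that
$$
0<\gamma<1,\qquad\text{or that}\qquad \gamma=1\ \text{ and $n$ is even.}
$$
Then $(\Hn,\Hn)$ has the $\gamma$-H\"older extension property.
\end{theorem}

Together with Theorem~\ref{T1}, this gives the full list of exponents.

\begin{corollary}
\label{T3}
The pair $(\Hn,\Hn)$ has the $\gamma$-H\"older extension property for all $\gamma<1$. It has the Lipschitz extension property if and only if $n$ is even.
\end{corollary}

It also answers Gromov's density question for contact manifolds of equal dimension, for all exponents less than one.

\begin{corollary}
\label{T4}
Let $V$ and $W$ be closed connected contact manifolds of dimension $2n+1$ with Carnot--Carath\'eodory metrics. Every continuous map $V\to W$ is a uniform limit of $\gamma$-H\"older maps, for each $\gamma<1$. If $n$ is even, it is a uniform limit of Lipschitz maps.
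\end{corollary}

In particular, the contact sphere $\Sph^3$ has $\gamma$-H\"older self-maps of degree $-1$ for all $\gamma<1$, although its Lipschitz self-maps have nonnegative degree.

\begin{remark}
The proof begins by extending a map outside a family of holes. On the boundary of each hole the map is an inside-out copy of a ball, which we call the core. Contact branched coverings allow us to trade a hole for many small holes whose cores have comparable total volume. Iterating this gives every $\gamma<1$. To reach $\gamma=1$ one has to decrease the total volume of the cores, and this is possible for even $n$.

Filling holes with small copies of the map under construction is an idea of Kaufman \cite{kaufman}, which Wenger and Young \cite{WY2,WY3} brought to the Heisenberg groups. The winding map used below is familiar from the theory of quasiregular mappings \cite{HH,FLP}. We also rely on Gromov's local $h$-principle for contact immersions (Theorem~\ref{T13}). Our extensions are far from injective, and we make no claim about H\"older embeddings or homeomorphisms.
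\end{remark}

\section{Preliminaries}

This section fixes notation and develops the tools for the proof of Theorem~\ref{T2}. Unless stated otherwise, constants $C,c$ depend on $n$ only. The Lebesgue measure of $E$ is $|E|$, and $Q=2n+2$. ``Near $K$'' means on an open neighborhood of $K$.

\subsection{The Heisenberg group}
We write points as $(z,t)=(x,y,t)$, with $z=x+iy\in\mathbb C^n$. The group law and the contact form are
$$
(x,y,t)*(x',y',t')=(x+x',y+y',t+t'+2y\cdot x'-2x\cdot y'),
$$
$$
\alpha=dt+2(x\cdot dy-y\cdot dx).
$$
Let $\|(z,t)\|=(|z|^4+t^2)^{1/4}$ be the Kor\'anyi norm, let $B=\{\|p\|\leq1\}$, and let $B^\circ$ be the interior of $B$. A \emph{similarity} of ratio $r$ is a map $p\mapsto q*\delta_rp$, where $\delta_r(z,t)=(rz,r^2t)$. A \emph{ball} $b$ is an image of $B$ under a similarity, and $sb$ is the concentric ball with $s$ times the radius. An \emph{automorphism} is a map $A(z,t)=(Lz,\lambda t)$, where $L$ is real linear and multiplies the symplectic form by $\lambda>0$. We put $\|A\|=\|L\|$. Left translations and automorphisms are affine maps of $\R^{2n+1}$. The lattice $\Gamma=\Z^{2n+1}$ is a subgroup, and $\delta_2\Gamma\subset\Gamma$. The map
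$$
\kappa(x,y,t)=(x,-y,-t)
$$
is an isometry which preserves $B$ and satisfies $\kappa^*\alpha=-\alpha$.

Contact immersions, contact embeddings and contactomorphisms are smooth maps between manifolds of the same dimension, and they always preserve the coorientation: $\psi^*\alpha=\lambda\alpha$ with $\lambda>0$. Such a map ``of a compact set'' is understood to be defined near that set. It is locally Lipschitz, and its Pansu differential $D\psi(p)$ is an automorphism which satisfies
\begin{equation}
\label{eq1}
\delta_{1/\tau}\big(\psi(p)^{-1}*\psi(p*\delta_\tau q)\big)\to D\psi(p)q
\quad\text{as }\tau\to0,
\end{equation}
locally uniformly in $p$ and $q$. Contact vector fields $X$ correspond bijectively to functions $\alpha(X)$. Hence they can be cut off, and an isotopy of contact embeddings of a compact set extends to a contact isotopy supported near its track.

We identify $\Sph=\Hn\cup\{\infty\}$ with the contact sphere $\{(z',w)\in\mathbb C^n\times\mathbb C:|z'|^2+|w|^2=1\}$ by the Cayley transform
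$$
(z,t)\mapsto\Big(\frac{2z}{1+\zeta},\frac{1-\zeta}{1+\zeta}\Big),\qquad \zeta=|z|^2-it.
$$
The Carnot--Carath\'eodory metric of $\Sph$ is comparable to $d$ on bounded subsets of $\Hn$. The \emph{inversion} $\iota(z',w)=(z',-w)$ is a contactomorphism of $\Sph$, and $\|\iota p\|=1/\|p\|$. The \emph{winding map} is
\begin{equation}
\label{eq2}
\pi_0(z',w)=\frac{(z',w')}{|(z',w')|},\qquad w'=\frac{w^2}{\sqrt2\,|w|}.
\end{equation}
It is a double covering of $\Sph$ branched along $E_0=\{w=0\}=\{|z|=1,\ t=0\}$. Since $\operatorname{Im}(\bar w'dw')=\operatorname{Im}(\bar w\,dw)$, it is a contact immersion off $E_0$. It is Lipschitz in the round metric and preserves horizontal curves, so it is Lipschitz in the Carnot--Carath\'eodory metric.

\subsection{Cells}
A compact set $K\subset\Hn$ is a \emph{cell} if there is $p\in K$ such that, for all neighborhoods $N$ of $K$ and $U$ of $p$, some contactomorphism with compact support in $N$ maps $K$ into $U$. Images of cells under contact embeddings are cells. Balls are cells, and so is any compact set that is star-shaped with respect to the dilations $\delta_r$. We call the image of $B$ under a contact embedding a \emph{contact ball}. If $N$ is a neighborhood of a cell $K$ and $s\geq1$, then by the definition there is a contactomorphism $\psi$ of $\Hn$ such that
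\begin{equation}
\label{eq3}
K\subset\psi(B^\circ),\qquad \psi(sB)\subset N.
\end{equation}

Put $u=t+2x\cdot y$, so that $\alpha=du-4y\cdot dx$. A \emph{prism} is a set
$$
\Omega\times\Delta=\{(x,u)\in\Omega,\ y\in\Delta\},
$$
where the \emph{base} $\Omega\subset\R^{n+1}$ and the set $\Delta\subset\R^n$ are compact and convex. A hyperplane $u=4y_0\cdot x+u_0$ in the base is \emph{admissible} if $y_0\in\Delta$. Left translations have the form $(x,y,u)\mapsto(x+x_0,y+y_0,u+u_0+4y_0\cdot x)$, so they preserve both notions. A prism is a cell. Indeed, we may assume that it contains $0$. Then it is shrunk to $0$, inside any of its neighborhoods, by the maps $(sx,y,su)$ followed by the maps $(x,sy,su)$.

\begin{lemma}
\label{T5}
Let $M\subset\Sph$ be open and connected, and let $K_1,\ldots,K_m$ be cells. Let $e_i:K_i\to M$ be contact embeddings with pairwise disjoint images, and let $e_i'$ be another such family. Then there is a contactomorphism $\chi$ with compact support in $M$ such that $\chi\circ e_i=e_i'$ near $K_i$ for all $i$.
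\end{lemma}

\begin{proof}
Let $p_i\in K_i$ be as in the definition of a cell. Apply the contact disc theorem \cite[Theorem~2.6.7]{geiges} to one $i$ at a time, in the complement of the points already treated. This gives $\chi_0$ with $\chi_0e_i=e_i'$ on a neighborhood $U_i$ of $p_i$. Choose $\rho_i$ supported in a small neighborhood of $K_i$ with $\rho_i(K_i)\subset U_i$. The maps $e_i\rho_ie_i^{-1}$ have disjoint supports and define a contactomorphism $\rho$ of $M$. Define $\rho'$ in the same way from the $e_i'$, and take $\chi=(\rho')^{-1}\chi_0\rho$.
\end{proof}

In particular, a contact embedding of a cell in $\Hn$ extends to a contactomorphism of $\Sph$ with compact support in $\Hn$.

\subsection{Splitting}
Let $K,K_1,\ldots,K_m\subset\Hn$ be compact. We say that $K$ \emph{splits} into $K_1,\ldots,K_m$, and write $K\prec(K_1,\ldots,K_m)$, if the following holds. For all open sets $K_i\subset V_i\subset\Hn$ there are a Lipschitz map $g:\Sph\to\Sph$ and contact embeddings $e_i:\Sph\setminus V_i\to\Sph$ such that
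\begin{enumerate}
\item[(i)] $g=\id$ near $K$, and $g\circ e_i=\id$ near $\Sph\setminus V_i$;
\item[(ii)] the sets $K$ and $D_i=e_i(\Sph\setminus V_i)$, $i=1,\ldots,m$, are pairwise disjoint;
\item[(iii)] every point has at most $m$ preimages under $g$.
\end{enumerate}
Note that $g(\partial D_i)\subset\partial V_i$. A point outside $\bigcup V_i$ has one preimage in each $D_i$ and no other, so
\begin{equation}
\label{eq4}
g\Big(\Sph\setminus\bigcup D_i\Big)\subset\bigcup V_i .
\end{equation}

The relation persists if we decrease $K$ or increase the $K_i$. It is invariant under contactomorphisms of $\Hn$, because on a large ball they agree with compactly supported ones. It is also transitive:
$$
K\prec(K_1,\ldots,K_m),\ \ K_1\prec(L_1,\ldots,L_k)
\ \Longrightarrow\ K\prec(L_1,\ldots,L_k,K_2,\ldots,K_m).
$$
To see this, first choose a map $h$ and embeddings $e_j'$ for the second splitting. Then choose $g$ for the first one, with $V_1$ so small that $h=\id$ near $\overline V_1$ and the images of the $e_j'$ miss $\overline V_1$. Replace $g$ on $D_1$ by $h\circ g$, and replace $e_1$ by the embeddings $e_1\circ e_j'$. A point of $V_1$ now has at most $m$ preimages outside $D_1$ and at most $k-1$ in $D_1$. For any other point these bounds are $m-1$ and $k$.

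All our splittings are built from the next one.

\begin{lemma}
\label{T6}
If an admissible hyperplane cuts $\Omega$ into two closed parts $\Omega_1$ and $\Omega_2$, then $\Omega\times\Delta\prec(\Omega_1\times\Delta,\Omega_2\times\Delta)$.
\end{lemma}

\begin{proof}
After a left translation, the prism $K=\Omega\times\Delta$ contains $0$ and $\Omega_1=\Omega\cap\{u\geq0\}$. Let $\Omega_0=\{x:(x,0)\in\Omega\}$, and fix neighborhoods $V_i$ of $\Omega_i\times\Delta$. Choose smooth convex functions $a_1,a_2\geq0$ on $\R^n$ which vanish on $\Omega_0$ and on $\Delta$ respectively. Let them grow so fast that
$$
G=\{(x,y):a_1(x)+a_2(y)\leq1\}
$$
is a small compact neighborhood of $\Omega_0\times\Delta$. For $0<s<1$ let
$$
H_s=\{u=4s\,x\cdot y\},\qquad \Pi_s=H_s\cap\{(x,y)\in G\},\qquad E_s=\partial\Pi_s .
$$
On $H_s$ we have $\alpha=4(s\,x\cdot dy-(1-s)\,y\cdot dx)$. The Liouville field of this form is $s\,x\cdot\partial_x+(1-s)\,y\cdot\partial_y$. It is transverse to $\partial G$, because $x\cdot\nabla a_1\geq a_1$ and $y\cdot\nabla a_2\geq a_2$. Therefore the $E_s$ are contact submanifolds. The set $E_{1/2}$ bounds a star-shaped domain in $H_{1/2}=\{t=0\}$, so it is isotopic to $E_0$ through contact submanifolds. By Gray's theorem and isotopy extension \cite[Theorem~2.6.12]{geiges}, each $E_s$ is the image of $E_0$ under a contactomorphism of $\Sph$. Conjugating \eqref{eq2}, we get a Lipschitz double covering $\pi:\Sph\to\Sph$ which is branched along $E_s$ and is a contact immersion elsewhere.

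Fix $s$ small and choose a small neighborhood $N$ of $K$. Then $\Pi_s\subset V_1\cap V_2$ and $N\cap H_s\subset\Pi_s\setminus E_s$. Moreover, the part $N_1$ of $N$ above $H_s$ lies in $V_1$, and the part $N_2$ below $H_s$ lies in $V_2$. The monodromy of $\pi$ along a loop is its intersection number with the disc $\Pi_s$ modulo $2$. Hence $\pi$ has two disjoint sections $\sigma_1,\sigma_2$ over $\Sph\setminus\Pi_s$, and they are interchanged across $\Pi_s$. So there is a section $\sigma$ over $N$ which equals $\sigma_i$ on $N_i$. Its image misses both sets $\sigma_i(\Sph\setminus V_i)$. By Lemma~\ref{T5}, $\sigma$ agrees near $K$ with a contactomorphism $\chi$ of $\Sph$. Take $g=\pi\circ\chi$ and $e_i=\chi^{-1}\circ\sigma_i$.
\end{proof}

\subsection{Subdivision of cells}
We now iterate Lemma~\ref{T6} and keep track of volume.

\begin{lemma}
\label{T7}
If $A$ is an automorphism with $\|A\|\leq c$, then $B$ splits into finitely many left translates of $A(B)$. They lie in $CB$, and no point belongs to more than $C$ of them.
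\end{lemma}

\begin{proof}
For $I\subset\{1,\ldots,n\}$ and $0<\tau\leq1$, let $\Lambda_{I,\tau}$ be the automorphism that multiplies by $\tau$ the coordinates $x_i$ with $i\in I$, the coordinates $y_i$ with $i\notin I$, and $t$. We claim that $B$ splits into sets
\begin{equation}
\label{eq5}
\Lambda_{I,\tau}(a*C_0B)\subset CB
\end{equation}
with distinct $a\in\Gamma$. The rotations $(x_i,y_i)\mapsto(y_i,-x_i)$ preserve $B$ and $\Gamma$, so we may assume that $I=\{1,\ldots,n\}$. The ball $B$ lies in the prism
$$
R=\{|x_i|\leq1,\ |u|\leq2,\ |y_i|\leq1\text{ for all }i\}.
$$
Cut its base successively by the admissible hyperplanes
\begin{equation}
\label{eq6}
u\in4\tau\Z,\qquad u-4x_i\in4\tau\Z\quad(i=1,\ldots,n).
\end{equation}
These divide $\R^{n+1}$ into translates of one parallelepiped by the lattice $\tau\Z^n\times4\tau\Z$. The claim follows from Lemma~\ref{T6}.

Write $A=O_1DO_2$, where $O_1,O_2\in U(n)$ and $D$ is diagonal with positive entries. Since $U(n)$ preserves $B$, we may assume that $A=D$. If $c$ is small, then $D=\delta_{C_0}^{\,n+1}D'$, where $D'$ multiplies $x_i$, $y_i$, $t$ by numbers $s_i$, $\lambda/s_i$, $\lambda$ that are at most $1$. We may assume that $1=s_0\geq s_1\geq\ldots\geq s_n\geq s_{n+1}=\lambda$. Then $D'$ is the product of the $n+1$ commuting maps $\Lambda_{I_j,\tau_j}$, where $I_j=\{i\geq j\}$ and $\tau_j=s_j/s_{j-1}$.

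Each set \eqref{eq5} has the form $T(B)$ with $T$ an affine contactomorphism, so we can apply the claim to it again. After $n+1$ rounds, with parameters $(I_j,\tau_j)$, we obtain translates of $D(B)$. All descendants of a piece $T(B)$ lie in $T(CB)$. For pieces with a common parent, the sets $T(CB)$ have bounded overlap, since they are the images under one map of the balls $a*CC_0B$, $a\in\Gamma$. Hence the final pieces have bounded overlap.
\end{proof}

It is essential that the constant in the next lemma does not depend on the shape of the cell.

\begin{lemma}
\label{T8}
Let $N$ be a bounded open neighborhood of a cell $K$, and let $\eps>0$. Then $K$ splits into balls $b_i$ of radii less than $\eps$ such that $3b_i\subset N$ and $\sum|b_i|\leq C|N|$.
\end{lemma}

\begin{proof}
Take $\psi$ as in \eqref{eq3}, with $s$ twice the constant of Lemma~\ref{T7}. By that lemma, $K$ splits into sets $\psi(p_j*\delta_\tau B)$ which have bounded overlap and lie in a compact subset of $N$ independent of $\tau$. By \eqref{eq1}, for small $\tau$ each of these sets lies in $\psi(p_j)*A_j(B)$, where $A_j=\delta_{2\tau}D\psi(p_j)$, and
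$$
|A_j(B)|\leq2^{Q+1}|\psi(p_j*\delta_\tau B)|.
$$
Apply Lemma~\ref{T7} to $A_j^{-1}\delta_r$ with $r$ small, and map the result by $A_j$. We see that $A_j(B)$ splits into balls of radius $r$ which lie in $A_j(CB)$ and have total volume at most $C|A_j(B)|$. It remains to translate these balls by $\psi(p_j)$ and sum over $j$.
\end{proof}

\begin{lemma}
\label{T9}
Let $N$ be an open neighborhood of a cell $K$. Let $O_1,\ldots,O_m\subset K$ be disjoint, nonempty, connected open sets, and let $U_j\subset O_j$ be a finite union of disjoint balls. Then
$$
K\prec(K_1,\ldots,K_m,L_1,\ldots,L_k),
$$
where $K_j\subset O_j$, the $L_i$ are cells in $N\setminus\bigcup U_j$, and almost every point lies in at most two of the $L_i$.
\end{lemma}

\begin{proof}
After a contactomorphism, $K$ lies in the interior of the prism $R$, and $R\subset N$. The $U_j$ are now unions of disjoint contact balls. Choose points $p_j\in O_j$ with distinct projections to the base. Cut $R$ by the hyperplanes \eqref{eq6}, with $\tau$ small, shifted so that they miss the $p_j$.

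Consider the piece that contains $p_j$. After a translation in $(x,u)$ which moves the projection of $p_j$ to $0$, this piece lies in
$$
R_j=\{|x_i|\leq C\tau,\ |y_i|\leq1\text{ for all }i,\ \ |t-2x\cdot y|\leq C\tau\}.
$$
We enlarge it to $R_j$. For small $\tau$ the sets $R_j$, translated back, are disjoint and lie in $R$. Each $R_j$ is the image of a prism under the rotation $(x,y)\mapsto(y,-x)$. Cut this prism by $n+1$ independent families of admissible hyperplanes that miss $p_j$. Do it so finely that the piece $K_j$ containing $p_j$ has Euclidean diameter at most $C\tau$. Then $K_j\subset O_j$ if $\tau$ is small.

Denote all the other pieces by $L_i$. They are cells, they cover almost every point at most twice, and they miss a small ball $b_j\subset O_j$ centered at $p_j$. By Lemma~\ref{T5} there is a contactomorphism supported in $\bigcup O_j$ which maps each $b_j$ over $U_j$. It preserves $K$, $N$ and every $O_j$. Apply it to the splitting.
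\end{proof}

\begin{lemma}
\label{T10}
Let $P\subset\Hn$ be a nonempty, bounded, connected open set with $|\partial P|=0$. Let $K\subset\Hn$ be a contact ball, and let $\eps>0$. Then $K$ splits into sets $K_j\subset T_j(P)$, where the $T_j$ are similarities of ratios less than $\eps$, the sets $T_j(P)$ lie in the $\eps$-neighborhood of $K$, and $\sum|T_j(P)|\leq2|K|$.
\end{lemma}

\begin{proof}
Let $\eta>0$. Finitely many disjoint small similar copies of $\overline P$ fill a fixed fraction of any bounded open set. By exhaustion, there are disjoint small copies $O_j=T_j(P)\subset K$, sets $U_j\subset O_j$ as in Lemma~\ref{T9}, and a small neighborhood $N$ of $K$ such that $|N\setminus\bigcup U_j|<\eta$. Lemma~\ref{T9} gives pieces $K_j\subset O_j$ and cells $L_i$ of total volume at most $2\eta$. By Lemma~\ref{T8}, the $L_i$ split into arbitrarily small balls of total volume at most $C\eta$. Each such ball $b$ lies in a similar copy of $P$ of volume at most $C_P|b|$, where $C_P$ depends on $P$ only. Choose $\eta$ so that $CC_P\eta\leq|K|$.
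\end{proof}

\subsection{Perforated maps}
A \emph{perforated map} on a set $X\subset\Sph$ is a map
$$
F:X\setminus\bigcup_j\phi_j(B^\circ)\to\Hn
\quad\text{such that}\quad
F\circ\phi_j=\psi_j\circ\iota\ \text{ on }\partial B,
$$
where $\phi_j:B\to\Sph$ and $\psi_j:B\to\Hn$ are contact embeddings. The \emph{holes} $\phi_j(B)$ are required to be pairwise disjoint and to lie in the interior of $X$. The sets $\psi_j(B)$ are the \emph{cores}. We call $F$ \emph{finite} if it is Lipschitz and has finitely many holes.

We will often fill holes in $\Hn$ and use the following observation. Suppose that we extend $F$ to a part of each hole by a map $F_j$ which equals $F$ on the boundary of that hole. Then the extension $\widetilde F$ satisfies
\begin{equation}
\label{eq7}
[\widetilde F]_\gamma\leq[F]_\gamma+2\sup_j[F_j]_\gamma ,
\end{equation}
because a geodesic which leaves a hole meets its boundary.

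\begin{lemma}
\label{T11}
Let $\psi,\psi_1,\ldots,\psi_m:B\to\Hn$ be contact embeddings, and suppose that $\psi(B)$ splits into sets $K_i\subset\psi_i(B^\circ)$. Let $\sigma_i>0$ and $\sum\sigma_i^Q\leq7^{-Q}$. Then there is a finite perforated map $F$ on $B$, with values in $\bigcup\psi_i(B)$, such that
$$
F=\psi\circ\iota\quad\text{and}\quad F\circ\phi_i=\psi_i\circ\iota\quad\text{on }\partial B,
$$
where $\phi_i$ is a similarity of ratio $\sigma_i$.
\end{lemma}

\begin{proof}
We first place disjoint balls $\phi_i(B)$ of radii $\sigma_i$ in $B^\circ$, in order of decreasing radius. Choose each center in $\frac12B$, outside the triples of the earlier balls. This is possible since $\sum(3\sigma_i)^Q<2^{-Q}$.

Extend $\psi$ to a contactomorphism of $\Sph$, and take $g$ and $e_i$ for $V_i=\psi_i(B^\circ)$. Each $\psi_i$ also extends to $\Sph$, and then $\psi_i\iota$ maps $B$ onto $\Sph\setminus V_i$. The maps $\iota\psi^{-1}e_i\psi_i\iota$ embed $B$ in $B^\circ$ with disjoint images. By Lemma~\ref{T5} they equal $\chi\phi_i$ for a contactomorphism $\chi$ supported in $B^\circ$. Put $F=g\psi\iota\chi$. Its values lie in $\bigcup\psi_i(B)$ by \eqref{eq4}.
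\end{proof}

\begin{lemma}
\label{T12}
Let $0<\gamma\leq1$ and $Z\subset\Hn$. Let $\phi_j$ be similarities, possibly composed with $\kappa$, of ratios $\sigma_j\leq\frac12$, such that the sets $\phi_j(B)\subset B^\circ$ are disjoint. Let $G_0:B\setminus\bigcup\phi_j(B^\circ)\to Z$ be $\gamma$-H\"older. Suppose that there are maps $S_j:Z\to Z$ such that
$$
[S_j]_1\leq\tfrac14\sigma_j^\gamma,\qquad G_0\circ\phi_j=S_j\circ G_0\ \text{ on }\partial B.
$$
Then $G_0$ has a $\gamma$-H\"older extension to $B$.
\end{lemma}

\begin{proof}
Let $G_{k+1}$ be equal to $G_0$ outside the holes and to $S_jG_k\phi_j^{-1}$ on the image under $\phi_j$ of the domain of $G_k$. Then $G_{k+1}$ extends $G_k$. By \eqref{eq7}, $[G_{k+1}]_\gamma\leq[G_0]_\gamma+\frac12[G_k]_\gamma$, so $[G_k]_\gamma\leq2[G_0]_\gamma$ for all $k$. The holes of $G_k$ have radii at most $2^{-k}$. Hence the union of the domains is dense in $B$, and we extend by continuity.
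\end{proof}

\subsection{The $h$-principle}
Let $X,Y\subset\Hn$ be open. A \emph{formal solution} from $X$ to $Y$ is a continuous family, indexed by $p\in X$, of $1$-jets at $p$ of local contact embeddings into $Y$. Using left translations, we write it as a pair $(f,\Phi)$ of continuous maps $f:X\to Y$ and $\Phi:X\to\mathcal G$. Here $\mathcal G$ is the group of $1$-jets at $0$ of local contact embeddings fixing $0$. This group is connected. A formal solution is \emph{holonomic} on an open set if it is there the $1$-jet of a contact immersion.

The next result is due to Gromov \cite[2.2.3 and 3.4.3]{gromov1}; see also \cite[Sections~15.2 and~16.1]{EM}.

\begin{theorem}
\label{T13}
Let $\Sigma\subset X$ be a compact polyhedron of positive codimension.
\begin{enumerate}
\item[(a)] Suppose that a formal solution is holonomic near a subpolyhedron $\Sigma_0\subset\Sigma$. Then on some neighborhood of $\Sigma$ it is homotopic to a holonomic one, through formal solutions that are unchanged near $\Sigma_0$.
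\item[(b)] Suppose that the $1$-jets of two contact immersions into $Y$ are homotopic near $\Sigma$ through formal solutions. Then on some neighborhood of $\Sigma$ the two immersions are joined by a smooth family of contact immersions into $Y$.
\end{enumerate}
\end{theorem}

We use part (a) to solve the contact equation outside contact balls, and part (b) to fill these balls with perforated maps.

\begin{lemma}
\label{T14}
Let $X_0\subset X$ be relatively closed, and let $(f,\Phi)$ be a formal solution from $X$ to $Y$ that is holonomic near $X\cap\partial X_0$. Let $K$ be compact and $N$ open, with $K\subset N\subset X$. Then there are a compact set $K'$ with $K\subset K'\subset N$, finitely many disjoint contact balls $D_j$ in the interior of $K'\setminus X_0$, and a formal solution from $X$ to $Y$ such that:
\begin{enumerate}
\item[(i)] it equals $(f,\Phi)$ near $X_0$ and outside a compact subset of $N$;
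\item[(ii)] it is holonomic near the closure of $K'\setminus(X_0\cup\bigcup D_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bricks $\delta_\eps(a*[-\frac12,\frac12]^{2n+1})$, $a\in\Gamma$, are parallelepipeds which tile $\Hn$. Let $K'$ be the union of the bricks that meet $K$. For small $\eps$, the solution is holonomic near the union $K''$ of those bricks of $K'$ that meet $\partial X_0$. Every other brick of $K'$ lies in $X_0$ or is disjoint from $X_0$. Let $\Sigma$ be the union of the boundaries of the bricks of the last kind. Apply Theorem~\ref{T13}(a) with $\Sigma_0=\Sigma\cap K''$, and cut off the homotopy in a small neighborhood of $\Sigma$.

In each brick of the last kind, the new solution is holonomic outside a compact subset of the interior. A brick is star-shaped with respect to the dilations about its center, so this subset lies in a smaller concentric brick, which is a cell. By \eqref{eq3} it lies in the interior of a contact ball $D_j$ inside the open brick.
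\end{proof}

\begin{lemma}
\label{T15}
Let $D\subset X$ be a contact ball, and let $(f,\Phi)$ be a formal solution from $X$ to $Y$ that is holonomic near $\partial D$. Then there is a finite perforated map on $D$ which equals $f$ near $\partial D$ and whose image and cores lie in $Y$. Its maps $\phi_j$ can be chosen to be similarities.
\end{lemma}

\begin{proof}
The last assertion follows from the first by Lemma~\ref{T5}. Since $D$ is contractible and $\mathcal G$ is connected, $(f,\Phi)$ is homotopic near $D$ to the $1$-jet of a similarity $f_0$ with $f_0(D)\subset Y$. By Theorem~\ref{T13}(b), there is a smooth family $f_s$ of contact immersions of a neighborhood of $\partial D$ into $Y$ which joins $f_0$ to $f_1=f$.

Identify $D$ with $\Sph\setminus B^\circ$ by a contactomorphism of $\Sph$. The $f_s$ are then defined on a shell $\{1/r'<\|p\|<r'\}$. Fix $r\in(1,r')$. Call $s$ \emph{good} if there is a finite perforated map $F$ on $\Sph\setminus B^\circ$ which equals $f_s$ near $\partial B$ and has image and cores in $Y$. Then $0$ is good, and we must show that $1$ is good.

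We claim that if $s$ is good, then $F$ can be chosen equal to $f_s$ on all of $\{1\leq\|p\|\leq r\}$. Suppose that $F=f_s$ on $\{1\leq\|p\|\leq1+2\eps\}$, where $1+2\eps<r$. Apply Lemma~\ref{T9} to $K=rB$, $N=r'B^\circ$, $O_1=(1+\eps)B^\circ$ and $U_1=B$, and then apply Lemma~\ref{T8} to the cells $L_i$. We get
$$
rB\prec(K_0,b_1,\ldots,b_m),\qquad K_0\subset(1+\eps)B^\circ,
$$
where the $b_i$ are balls with $3b_i\subset\{1<\|p\|<r'\}$, so small that $f_s$ is injective on $3b_i$. Take $g$ and $D_0,\ldots,D_m$ for $V_0=(1+\eps)B^\circ$ and $V_i=(2b_i)^\circ$.

A point of $B$ is its own preimage and has a preimage in each of $D_1,\ldots,D_m$, so it has no other. Together with \eqref{eq4}, this shows that $g$ maps $\Sph\setminus(B\cup\bigcup D_i)$ into $\{1<\|p\|<r'\}$. Define a new map to be $f_s\circ g$ on the closure of this set and $F\circ g$ on $D_0$. The two formulas agree near $\partial D_0$. The result is a finite perforated map which equals $f_s$ on $\{1\leq\|p\|\leq r\}$. Its holes are the images under $e_0$ of the holes of $F$, with the same cores, and the sets $D_1,\ldots,D_m$, with cores $f_s(2b_i)$. This proves the claim.

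There is $\eta>0$ such that $|s'-s|<\eta$ implies $f_{s'}=f_s\circ\chi$ near $\partial B$, for a contactomorphism $\chi$ supported in $\{1/r<\|p\|<r\}$. Indeed, we can lift the family $f_{s'}$ through the immersion $f_s$ for a short time and cut off the resulting isotopy. If $s$ is good, take $F$ as in the claim and extend it by $f_s$ to $\{1/r\leq\|p\|\leq1\}$. Then $F\circ\chi$ shows that $s'$ is good. Hence every $s$ is good.
\end{proof}

\subsection{Whitney extension with holes}

\begin{lemma}
\label{T16}
Let $0<\gamma\leq1$. There are a constant $C$ and a finite set $\mathcal M$ of contact embeddings $B\to\Hn$, depending only on $n$ and $\gamma$, with the following property. If $A\subset\Hn$ is closed and nonempty, and $f:A\to\Hn$ satisfies $[f]_\gamma\leq1$, then $f$ extends to a perforated map $F$ on $\Hn$ with $[F]_\gamma\leq C$. Each $\phi_j$ is a similarity, of ratio $\sigma_j$, and
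\begin{equation}
\label{eq8}
\psi_j=\theta_j\circ\mu_j,\quad\text{where $\mu_j\in\mathcal M$ and $\theta_j$ is a similarity of ratio at most $\sigma_j^\gamma$.}
\end{equation}
\end{lemma}

\begin{proof}
Fix $\ell\geq1$ such that every point is at distance less than $\ell$ from $\Gamma$. Consider the pairs $i=(p,k)$ with
$$
k\in\Z,\qquad p\in\delta_{2^{-k}}\Gamma,\qquad 10\,\ell\,2^{-k}\leq d(p,A)\leq40\,\ell\,2^{-k}.
$$
Let $W_i$ be the open $d$-ball of radius $\ell2^{-k}$ about $p$. These balls cover $\Hn\setminus A$. If $5W_i$ meets $5W_{i'}$, then $|k-k'|\leq3$. So we can color the indices with a bounded number of colors in such a way that the balls $5W_i$ of one color are disjoint.

Put $l=\lfloor\gamma k\rfloor$. Choose a point $a_i\in A$ nearest to $p$, and a point $q_i\in\delta_{2^{-l}}\Gamma$ with $d(q_i,f(a_i))\leq\ell2^{-l}$. To \emph{normalize at $i$} is to use the coordinates $v\mapsto p*\delta_{2^{-k}}v$ in the domain and $v\mapsto q_i*\delta_{2^{-l}}v$ in the target. We say that an object on $\Hn\setminus A$ has \emph{finite type} if its normalized restrictions to the balls $5W_i$ belong to a finite list which depends only on $n$ and $\gamma$. If $5W_i$ meets $5W_{i'}$, then the changes of coordinates between the two normalizations belong to such a finite list. Indeed, they consist of dilations by bounded powers of $2$ and translations by bounded elements of a fixed lattice.

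Let $\chi_i$ be the partition of unity obtained in the usual way from rescaled copies of one bump function, with $\chi_i$ supported in $2W_i$. Define a formal solution on $\Hn\setminus A$ by
$$
f_0=\sum\chi_iq_i,\qquad \Phi_0=\delta_\lambda,\quad\text{where }\lambda=\sum\chi_i2^{k-l}.
$$
The first sum is taken in $\R^{2n+1}$. Similarities are affine, so $(f_0,\Phi_0)$ has finite type.

Start with $X_0=\varnothing$ and go through the colors. For each $i$ of the current color, apply Lemma~\ref{T14} in the normalized coordinates, with $X=5W_i$, $N=2W_i$ and $K=\overline W_i$. Add the resulting set $K'$ to $X_0$. The new solution is again holonomic near $\partial X_0$ in $\Hn\setminus A$. We make all choices by a fixed rule that depends only on the normalized data on $5W_i$. By induction, the formal solution, the set $X_0$ and the family of contact balls have finite type after each color. In the end we obtain
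\begin{equation}
\label{eq9}
\begin{gathered}
\text{a formal solution $(f_1,\Phi_1)$ on $\Hn\setminus A$ which is holonomic near}\\
\text{every point not in the interior of one of the contact balls $D$.}
\end{gathered}
\end{equation}
The balls $D$ are disjoint, and each lies in some $2W_i$. Replace $f_1$ on each $D$ by a perforated map from Lemma~\ref{T15}, with $Y=\Hn$, again by a fixed rule. Let $F$ be the resulting map, extended by $f$ on $A$.

The map $F$, together with its holes and cores, has finite type. This gives \eqref{eq8}, after we absorb a fixed dilation into the models. It also shows that on $2W_i$ the map $F$ is $C2^{k-l}$-Lipschitz and stays within distance $C2^{-\gamma k}$ of $f(a_i)$. Let $v\in W_i$ and $v'$ be points in the domain of $F$. If $d(v,v')<\ell2^{-k}$, the Lipschitz bound gives $d(F(v),F(v'))\leq Cd(v,v')^\gamma$. Otherwise both points are within distance $Cd(v,v')$ of $A$, and the same estimate follows by comparing $F(v)$ and $F(v')$ with values of $f$ at nearby points of $A$.
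\end{proof}

\section{Proof of Theorem~\ref{T2}}

It suffices to extend a single map.

\begin{lemma}
\label{T17}
If $\gamma$ and $n$ are as in Theorem~\ref{T2}, then there is a $\gamma$-H\"older map $G:B\to\Hn$ such that $G=\iota$ on $\partial B$.
\end{lemma}

Assume this for a moment, and let $f:A\to\Hn$ be $\gamma$-H\"older. We may suppose that $A$ is closed and nonempty and, after a dilation, that $[f]_\gamma=1$. Let $F$ be given by Lemma~\ref{T16}. Extend each $\mu\in\mathcal M$ to a contactomorphism of $\Hn$, and fill the $j$th hole with
$$
\theta_j\circ\mu_j\circ G\circ\phi_j^{-1}.
$$
By \eqref{eq8}, the H\"older constants of these maps are at most $\max_{\mu\in\mathcal M}[\mu\circ G]_\gamma$. Theorem~\ref{T2} now follows from \eqref{eq7}.

\subsection{Proof of Lemma~\ref{T17} for $\gamma<1$}
By Lemma~\ref{T7}, for small $\tau$ the ball $B$ splits into at most $C\tau^{-Q}$ balls $b_i\subset CB$ of radius $\tau$. Let $S_i$ be the similarity with $S_i(B)=2b_i$. Lemma~\ref{T11} applies with $\psi=\id$, $\psi_i=S_i$ and $\sigma_i=c\tau$. It gives a finite perforated map $G_0$ such that $G_0=\iota$ and $G_0\phi_i=S_iG_0$ on $\partial B$. If $\tau$ is small, then $G_0$ takes values in $Z=2CB$, we have $S_i(Z)\subset Z$, and
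$$
[S_i]_1=2\tau\leq\tfrac14(c\tau)^\gamma .
$$
Lemma~\ref{T12} gives the required map. \qed

\subsection{Proof of Lemma~\ref{T17} for $\gamma=1$ and even $n$}
The argument above fails for $\gamma=1$, because the cores have too much volume. We will construct a perforated map whose cores avoid the origin. Then we will inflate a neighborhood of the origin without changing the volume of the cores.

\smallskip
\noindent\emph{Step 1. Cores that avoid the origin.}
We claim that there is a Lipschitz perforated map $F$ on $B$ such that:
\begin{enumerate}
\item[(a)] $F=\iota\circ\kappa$ on $\partial B$;
\item[(b)] the $\phi_j$ are similarities, and \eqref{eq8} holds with $\gamma=1$ and some finite set $\mathcal M$;
\item[(c)] all cores lie in a compact set $Z_0\subset\Hn\setminus\{0\}$.
\end{enumerate}

Run the construction of Lemma~\ref{T16} for $A=\partial B$ and the Lipschitz map $f=\iota\circ\kappa$, and restrict it to $B$. Consider the stage \eqref{eq9}. Since that solution has finite type, $f_1$ extends continuously to $\partial B$ by $f$. Choose $r'<1$ such that $f_1\neq0$ on $\{r'\leq\|p\|\leq1\}$. For $r<1$, let $X_0$ be the union of $\{r\leq\|p\|<1\}$ and of the contact balls $D$ that meet this set. Take $r$ so close to $1$ that $X_0\subset\{\|p\|>r'\}$, and that the cores produced in these balls lie in $\{\frac12\leq\|p\|\leq2\}$. The solution is holonomic near $B^\circ\cap\partial X_0$.

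The inversion preserves the orientation of $\Sph$ and interchanges the two sides of $\partial B$. So it has degree $-1$ on $\partial B$, while $\kappa$ has degree $(-1)^{n+1}$. \emph{Since $n$ is even, $f$ has degree one.} By Hopf's theorem, we can redefine $f_1$ in $r'B^\circ$ so that it is continuous, is the identity near $0$, and vanishes only at $0$. Since $\mathcal G$ is connected, we can also change $\Phi_1$ in a small neighborhood of $0$ so that it is the identity near $0$. The new formal solution is holonomic near a small ball $\eps_0B$, and it maps $X=B^\circ\setminus\{0\}$ to $Y=\Hn\setminus\{0\}$.

Add $\eps_0B\setminus\{0\}$ to $X_0$. Apply Lemma~\ref{T14} with these sets $X$, $Y$, $X_0$ and with $K=\overline{X\setminus X_0}$. Fill the finitely many new contact balls by Lemma~\ref{T15} with target $Y$. Keep the original fillings of the balls $D\subset X_0$. The resulting map $F$ is locally Lipschitz on its domain in $B^\circ$. Outside a compact subset of $B^\circ$ it agrees with the Lipschitz map of Lemma~\ref{T16}. Hence it is Lipschitz. Adding finitely many models to $\mathcal M$, we obtain (a)--(c).

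\smallskip
\noindent\emph{Step 2. Inflation.}
We claim that for every $M>0$ there is a contactomorphism $\Psi$ of $\Hn$ such that
\begin{equation}
\label{eq10}
\Psi^*\alpha=\alpha\ \text{ near }Z_0,\qquad |\Psi(B)|\geq M.
\end{equation}
Choose $\eps_1>0$ so small that the cylinder $U=\{|z|\leq2\eps_1,\ 0\leq t\leq\eps_1\}$ lies in $B\setminus Z_0$. Let $h=h_1(t)h_2(|z|)$, where $h_1$ increases smoothly from $0$ to $1$ on $[0,\eps_1]$, $h_2$ decreases smoothly from $1$ to $0$ on $[\eps_1,2\eps_1]$, and both are constant outside these intervals. The contact vector field $\xi$ with $\alpha(\xi)=h$ is bounded and satisfies
$$
\mathcal L_\xi\alpha=(\partial_th)\,\alpha,\qquad
dt(\xi)=h-\tfrac12\,z\cdot\nabla_zh\geq0 .
$$
Let $\Psi$ be its flow at a time $s>0$. A point outside $U$ is either stationary or stays in $\{t>\eps_1\}$, where $\partial_th=0$. Hence $\Psi^*\alpha=\alpha$ outside $U$.

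On $\{|z|\leq\eps_1,\ t\geq\eps_1\}$ we have $\xi=\partial_t$. So the backward trajectory of a point of $\{|z|\leq\eps_1,\ \eps_1\leq t\leq\eps_1+s\}$ enters $U$ by time $s$. It then stays in $U$, since $t$ does not increase along it and the bottom and the side of $U$ are stationary. Thus $\Psi(B)$ contains this long cylinder, and \eqref{eq10} holds for large $s$.

\smallskip
\noindent\emph{Step 3. Refining the holes.}
By Lemma~\ref{T8} there is a constant $C_1$, depending only on $\mathcal M$, such that each model core $\mu(B)$ splits into arbitrarily small balls, arbitrarily close to it, of total volume at most $C_1$. Fix $\Psi$ as in \eqref{eq10} with
$$
M=2\cdot56^Q\,C_1,
$$
and put $P=\Psi(B^\circ)$. Let $Z_1$ be a bounded set which contains the image of $F$ and a neighborhood of $Z_0$. Let $Z\supset\Psi(Z_1)$ be a closed $d$-ball centered at $0$.

Fix the splittings of the model cores so finely that the following holds. For every $j$ and every ball $b$ in the splitting of $\mu_j(B)$, the set $\theta_j(3b)$ lies in $Z_1$, and there is an automorphism $A$ with
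\begin{equation}
\label{eq11}
\|D\Psi(p)A^{-1}\|\leq2\qquad\text{for all }p\in\theta_j(3b).
\end{equation}
Moreover, $A$ is volume preserving and is taken from a fixed finite set. This is possible because the $\theta_j$ have ratios at most $1$, and $D\Psi$ is uniformly continuous and volume preserving near $Z_0$.

Apply Lemma~\ref{T10} to the contact ball $A(b)$ and the set $P$, and map the result by $A^{-1}$. We see that $b$ splits into subsets of sets $A^{-1}T\Psi(B^\circ)$, where the $T$ are similarities. Their ratios $s_T$ satisfy $\sum s_T^Q\leq2|b|/M$. We may take them so small that
\begin{equation}
\label{eq12}
A^{-1}T(2Z)\subset3b,\qquad A^{-1}T\Psi(B)\subset3b .
\end{equation}
Summing over the balls $b$ of one model core, we get
$$
\sum(8s_T)^Q\leq8^Q\cdot\frac{2C_1}{M}=7^{-Q}.
$$
Lemma~\ref{T11} therefore gives a finite perforated map $F_j$ on $B$ with boundary values $\mu_j\circ\iota$. Its holes are given by similarities $\phi_T$ of ratios $8s_T$, and $F_j\phi_T=A^{-1}T\Psi\iota$ on $\partial B$. The construction depends only on $\mu_j$ and on the choice of $A$ for each $b$. So we can arrange that only finitely many distinct maps $F_j$ occur.

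Fill the $j$th hole of $F$ with $\theta_jF_j\phi_j^{-1}$. By \eqref{eq7} and \eqref{eq8}, the resulting perforated map $\widetilde F$ is Lipschitz. By \eqref{eq12}, it takes values in $Z_1$.

\smallskip
\noindent\emph{Step 4. Conclusion.}
Let $G_0=\Psi\circ\widetilde F\circ\kappa$. This is a Lipschitz map into $Z$, and $G_0=\Psi\circ\iota$ on $\partial B$ by (a). Its holes are given by the maps $\phi=\kappa\phi_j\phi_T$, of ratios $\sigma=8s_T\sigma_j\leq\frac17$. On $\partial B$ we have
$$
G_0\circ\phi=S\circ G_0,\qquad\text{where }S=\Psi\,\theta_j\,A^{-1}\,T .
$$
By \eqref{eq12}, $S(Z)\subset\Psi(Z_1)\subset Z$. Geodesics between points of $Z$ stay in $2Z$. So \eqref{eq8}, \eqref{eq11} and \eqref{eq12} show that the Lipschitz constant of $S$ on $Z$ is at most
$$
2\sigma_js_T=\tfrac14\sigma .
$$
By Lemma~\ref{T12}, $G_0$ has a Lipschitz extension to $B$. Its composition with $\Psi^{-1}$ is the required map $G$. This completes the proof of Lemma~\ref{T17} and of Theorem~\ref{T2}. \qed

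\subsection{Proof of Corollary~\ref{T4}}
In this proof constants depend on $V$, $W$ and $\gamma$. Darboux charts are locally bi-Lipschitz. So Theorem~\ref{T2} gives $r_0>0$ such that a map $f$ into $W$, defined on a nonempty subset of a ball of radius $2r\leq r_0$ in $V$, extends to that ball with H\"older constant $C[f]_\gamma$ whenever $[f]_\gamma r^\gamma\leq r_0$.

Let $h:V\to W$ be continuous, and let $r$ be small. Choose a maximal $r$-separated set in $V$. Color it with a bounded number of colors so that points of one color are at distance more than $10r$ from each other. Let $\omega$ be the largest oscillation of $h$ on a ball of radius $10r$, and put $f=h$ on the separated set.

Go through the colors. For each point $p$ of the current color, extend the part of $f$ already defined in $B(p,2r)$ to that ball, and keep the new values only in $B(p,r)$. By induction, after each color we have
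$$
d(f,h)\leq C\omega,\qquad d(f(v),f(v'))\leq C\omega\,\big(d(v,v')/r\big)^\gamma\quad\text{if }d(v,v')\leq4r .
$$
Here the second bound comes from the local extension if $d(v,v')\leq r$, and from the first bound otherwise. Since the number of colors is bounded and $\omega\to0$ as $r\to0$, every step is legitimate for small $r$. The final map is $\gamma$-H\"older on $V$ and is within $C\omega$ of $h$. \qed

\begin{thebibliography}{99}

\bibitem{BF} Z. M. Balogh, K. F\"assler, Rectifiability and Lipschitz extensions into the Heisenberg group. \emph{Math. Z.} 263 (2009), 673--683.

\bibitem{BLP} Z. M. Balogh, U. Lang, P. Pansu, Lipschitz extensions of maps between Heisenberg groups. \emph{Ann. Inst. Fourier} 66 (2016), 1653--1665.

\bibitem{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle.} Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.

\bibitem{FLP} K. F\"assler, A. Lukyanenko, K. Peltonen, Quasiregular mappings on sub-Riemannian manifolds. \emph{J. Geom. Anal.} 26 (2016), 1754--1794.

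\bibitem{geiges} H. Geiges, \emph{An introduction to contact topology.} Cambridge University Press, 2008.

\bibitem{gromov1} M. Gromov, \emph{Partial differential relations.} Springer, 1986.

\bibitem{gromov2} M. Gromov, Carnot--Carath\'eodory spaces seen from within. In: \emph{Sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

\bibitem{HMS} P. Haj\l asz, J. Mirra, A. Schikorra, H\"older continuous mappings, differential forms and the Heisenberg groups. arXiv:2503.11506.

\bibitem{HS} P. Haj\l asz, A. Schikorra, On the Gromov non-embedding theorem. arXiv:2303.12960.

\bibitem{HH} J. Heinonen, I. Holopainen, Quasiregular maps on Carnot groups. \emph{J. Geom. Anal.} 7 (1997), 109--148.

\bibitem{kaufman} R. Kaufman, A singular map of a cube onto a square. \emph{J. Differential Geom.} 14 (1979), 593--594.

\bibitem{WY1} S. Wenger, R. Young, Lipschitz extensions into jet space Carnot groups. \emph{Math. Res. Lett.} 17 (2010), 1137--1149.

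\bibitem{WY2} S. Wenger, R. Young, Lipschitz homotopy groups of the Heisenberg groups. \emph{Geom. Funct. Anal.} 24 (2014), 387--402.

\bibitem{WY3} S. Wenger, R. Young, Constructing H\"older maps to Carnot groups. arXiv:1810.02700.

\end{thebibliography}

\end{document}
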